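\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\title{Topological mirror symmetry for K3 fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Topological mirror symmetry for Higgs bundles compares two Calabi--Yau spaces over a common base whose generic fibres are derived equivalent. In that setting the generic fibres are torsors under abelian varieties. We prove the analogous statement for fibrations in K3 surfaces, in every dimension and with no condition on the singular fibres. Two smooth minimal K3 fibrations with derived equivalent generic fibres have isomorphic direct images, the same Hodge numbers when they are projective, and isomorphic rational topological K-theories. We also treat twists by Brauer classes on the total spaces, and stringy $E$-functions of singular total spaces.

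Although a K3 surface has no group structure, some of its symmetric powers are birational to abelian fibrations. We use $\chi$-independence to compare the $p$-adic volumes of these symmetric powers. We then prove a cancellation theorem which recovers the volume of the surface itself.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Mirror symmetry for dual fibrations}
The moduli spaces of $\mathrm{SL}(r)$- and $\mathrm{PGL}(r)$-Higgs bundles are fibred over the same base. Their generic fibres are torsors under dual abelian varieties, and they are derived equivalent after a twist. Hausel--Thaddeus~\cite{HaTh} predicted that the total spaces have the same stringy Hodge numbers, and Groechenig--Wyss--Ziegler~\cite{GWZ} proved this by $p$-adic integration. Versions in topological K-theory are due to Groechenig--Shen~\cite{GS} in the coprime case and to P\u{a}durariu--Toda~\cite{PT} beyond it. These theorems suggest a question in which abelian varieties play no role.

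\begin{quest}\label{quest}
Let $f\colon X\to B$ and $g\colon Y\to B$ be projective surjective morphisms from smooth varieties whose canonical classes are pulled back from $B$. If the generic fibres are derived equivalent over $\CC(B)$, is $Rf_*\QQ_X\cong Rg_*\QQ_Y$?
\end{quest}

For isomorphic generic fibres, this is the setting of Batyrev's theorem on birational Calabi--Yau manifolds~\cite{Ba1}. Dual abelian fibrations are treated in~\cite{GWZ}; see also~\cite{LW,An}. The argument there depends on the group structure of the fibres, through Tate duality and the equality of the $p$-adic volumes of dual abelian varieties.

The first case with no such structure is that of K3 surfaces. For threefolds, Bridgeland--Maciocia~\cite{BM} showed that a fine relative moduli space of stable sheaves with two-dimensional fibres is smooth and derived equivalent to the original fibration. In higher dimensions such an equivalence is not known in general. It would also not be known to imply the equality of Hodge numbers, whose derived invariance is an open problem; see~\cite{PS,Ab} for partial results. In this paper we answer Question~\ref{quest} for K3 fibrations of any dimension.

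\subsection{Main theorem}
Let $B$ be a normal quasi-projective complex variety. A \textit{minimal K3 fibration} is a projective surjective morphism $f\colon X\to B$ such that $X$ has Gorenstein canonical singularities, a positive power of $\omega_X$ is pulled back from $B$, and the generic fibre is a smooth K3 surface. We do not assume that $f$ is flat.

A twisted K3 surface $(T,\beta)$ is a \textit{Mukai dual} of $(S,\alpha)$ if it parametrizes a family of semistable twisted sheaves on $S$ which induces a derived equivalence; see Definition~\ref{def:dual}. Our main result is the following.

\begin{thm}\emph{(Theorem~\ref{thm:final})}\label{thm:main}
Let $f\colon X\to B$ and $g\colon Y\to B$ be minimal K3 fibrations with generic fibres $S$ and $T$. Assume one of the following:
\begin{enumerate}
\item[(a)] there is a $\CC(B)$-linear exact equivalence $D^b(S)\simeq D^b(T)$;
\item[(b)] there are $\alpha\in\Br(X)$ and $\beta\in\Br(Y)$ such that $(T,\beta)$ is a Mukai dual of $(S,\alpha)$.
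\end{enumerate}

(1) The stringy $E$-functions of $X$ and $Y$ are equal. In particular, if $X$ and $Y$ are smooth and projective, then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$.

(2) If $X$ and $Y$ are smooth, then there are isomorphisms
\[
Rf_*\QQ_X\cong Rg_*\QQ_Y,\qquad
\mathcal{K}^{\mathrm{top}}_B(D^b(X,\alpha))_{\QQ}\cong\mathcal{K}^{\mathrm{top}}_B(D^b(Y,\beta))_{\QQ},
\]
where $\alpha$ and $\beta$ are trivial in case (a).
\end{thm}

Here $\mathcal{K}_B^{\mathrm{top}}$ is relative topological K-theory~\cite{Mo}. By part (2), the fibres of $f$ and $g$ over every point of $B$ have the same Betti numbers, however singular they are. The surfaces $S$ and $T$ need not be isomorphic, even over an algebraic closure. The first untwisted example of Picard rank one is a K3 surface $(S,h)$ of degree $12$ together with the moduli space of sheaves with Mukai vector $(2,h,3)$.

\subsection{Symmetric powers}
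As in~\cite{GWZ}, the theorem is reduced to a comparison of the fibres of $f$ and $g$ over $p$-adic points of $B$. We make this comparison in two steps. For a surface $S$ over a $p$-adic field with a volume form $\omega$, let $c_n(S,\omega)$ be the volume of its $n$-th symmetric power.

The first step is Theorem~\ref{thm:sym}. It gives
\begin{equation}\label{intro:cn}
c_n(S,\omega)=c_n(T,\omega')
\end{equation}
for a sparse infinite set of integers $n$. To prove it, we find a moduli space of sheaves which is birational both to a Beauville--Mukai system on $S$ and to one on $T$. We integrate its gerbe along each of the two Lagrangian fibrations and obtain the two sides of (\ref{intro:cn}). The integration along the fibres is the $p$-adic form of $\chi$-independence, which we take from~\cite{GWZ} and Carocci--Orecchia--Wyss~\cite{COW}; see also~\cite{GWZ2}. Related birational maps induced by Fourier--Mukai transforms were used by Sawon~\cite{Sa}. The Hilbert schemes of $S$ and $T$ themselves need not be birational~\cite{MMY}.

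The second step is Theorem~\ref{thm:cancel}, which deduces (\ref{intro:cn}) for $n=1$. The number $c_n$ is a polynomial in the volumes of $S$ over all extensions of degree at most $n$, so one equation does not determine $c_1$. We therefore use (\ref{intro:cn}) over all tame extensions at once. Over an extension where the difference of the volumes is nearly maximal, the ramified terms are suppressed by their discriminants, and the unramified terms are controlled by a sign argument.

\subsection{Complements}
We do not construct a derived equivalence between $X$ and $Y$, and we do not address the conjectural equivalence of BPS categories which motivates~\cite{PT}. The isomorphisms in Theorem~\ref{thm:main} are rational, and we do not show that they are induced by an extension of the Fourier--Mukai kernel.

The Brauer classes are required to be defined on the total spaces. Classes defined only on the generic fibres would be needed for an analogue of the non-coprime case of~\cite{PT}. Our proof does not cover them, because Section~\ref{sec:cancel} uses the positivity of volumes.

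\subsection{Notation and convention}
A \textit{$p$-adic field} is a finite extension $F$ of $\QQ_p$. We write $\cO_F$ for its ring of integers, $k_F$ for its residue field, and $q_F=\#k_F$. The unramified extension of degree $s$ is denoted by $F_s$. A uniformizer has absolute value $q_F^{-1}$, and $\cO_F$ has measure one. A top degree form $\nu$ on a smooth $F$-variety defines a measure $|\nu|$ on the set of $F$-points, for which subvarieties of smaller dimension have measure zero. The ramification index of $L/F$ is denoted by $e(L/F)$.

\section{One-dimensional sheaves on Mukai dual surfaces}
In this section we construct a moduli space with two Lagrangian fibrations. We work over a field $K$ of characteristic zero.

\subsection{Mukai duals}
A \textit{twisted K3 surface} is a projective K3 surface $S$ together with a class $\alpha\in\Br(S)$. We call a torsion-free twisted sheaf $G$ \textit{slope semistable} if the ordinary sheaf $\mathcal{H}om(G,G)$ is slope semistable. In characteristic zero this agrees with the usual notion.

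\begin{defn}\label{def:dual}
We say that $(T,\beta)$ is a \textit{Mukai dual} of $(S,\alpha)$ if there are an ample divisor $H$ on $S$ and an $\alpha^{-1}\boxtimes\beta$-twisted coherent sheaf $P$ on $S\times T$, flat over $T$, such that:
\begin{enumerate}
\item for every geometric point $y$ of $T$, the sheaf $P_y$ is torsion-free and slope semistable with respect to $H$;
\item the functor $\Phi\colon D^b(S,\alpha)\to D^b(T,\beta)$ with kernel $P$ is an equivalence.
\end{enumerate}
\end{defn}

The following lemma reduces case (a) of Theorem~\ref{thm:main} to case (b). It is essentially contained in~\cite[Section~1.4]{HT}, and we include the argument.

\begin{lemma}\label{lem:untwisted}
Suppose that $\overline{K}\cong\CC$. If $S$ and $T$ are K3 surfaces with $D^b(S)\simeq D^b(T)$ over $K$, then $T$ is a Mukai dual of $S$.
\end{lemma}

\begin{proof}
An equivalence $\Psi\colon D^b(T)\to D^b(S)$ has a kernel by Orlov's theorem. Let $v=(r,\ell,s)$ be the Mukai vector of the image of a geometric point, and let $w$ be that of $\Psi(\cO_T)$. Both are Galois invariant, and we have $v^2=0$ and $\langle v,w\rangle=-1$. Shifts, twists by an ample line bundle and the spherical twist in $\cO_S$ are defined over $K$. Composing with them, we may assume that $r>0$.

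Choose $H$ general among the Galois invariant ample classes. Suppose that a Gieseker semistable sheaf with vector $v$ has a Jordan--H\"older factor with vector $u=(r',\ell',s')$, where $0<r'<r$. The walls are locally finite, so $r\ell'-r'\ell$ is orthogonal to every invariant divisor class. We also have $s'/r'=s/r$. Hence $u-(r'/r)v$ is orthogonal to $w$, and $\langle u,w\rangle=-r'/r$ is not an integer. This contradiction shows that all semistable sheaves with vector $v$ are stable.

By~\cite{Mu2}, their moduli space $T'$ is a K3 surface. Since $\Psi(\cO_T)$ is defined over $K$ and $\langle v,w\rangle=-1$, there is a universal sheaf over $K$, and it induces an equivalence. The resulting equivalence $D^b(T)\simeq D^b(T')$ preserves the class of a point. It thus induces a Hodge isometry $H^2(T_{\overline K})\to H^2(T'_{\overline K})$ whose \'etale realization is Galois equivariant. After composing with a sign and a unique element of the Weyl group, the isometry preserves ample cones, and by uniqueness it is still equivariant. The Torelli theorem gives a unique isomorphism inducing it, which therefore descends to $K$.
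\end{proof}

\subsection{Beauville--Mukai systems}
Fix a non-zero two-form $\omega$ on $S$. Over $\overline K$, a simple twisted sheaf $E$ has a smooth versal deformation space with tangent space $\Ext^1(E,E)$. It carries the symplectic form
\[
\Omega(\xi,\xi')=\int_S\operatorname{tr}(\xi\circ\xi')\wedge\omega;
\]
see~\cite{Mu1,Yo}. We recall the description of $\Omega$ by the Atiyah class~\cite[Sections~10.1 and~10.3]{HL}. Fix a non-zero $\alpha$-twisted vector bundle $G$. For a flat family $\mathcal{E}$ over a smooth variety $W$, the form induced on $W$ is
\begin{equation}\label{eq:corr}
\Omega_W=Z^*\omega,\qquad Z\in\QQ\cdot\operatorname{ch}_2(\mathcal{E}\otimes G^\vee)\subset\mathrm{CH}^2(W\times S)_\QQ .
\end{equation}
The twisted case follows from the untwisted one, since tensoring with $G^\vee$ multiplies traces by the rank of $G$.

Let $D$ be a base point free divisor on $S$ with $D^2=2n-2>0$. Then $|D|\cong\mathbb{P}^n$, and the smooth members form a dense open subset $|D|^{\mathrm{sm}}$. They are geometrically connected of genus $n$. Let $\cM$ be the stack of $\alpha$-twisted line bundles on these curves with a fixed Galois invariant numerical class. If it is non-empty, we call it a \textit{Beauville--Mukai system of genus $n$}. There are morphisms
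\[
\cM\to M\to|D|^{\mathrm{sm}},
\]
where the first is a $\mathbb{G}_m$-gerbe and the second is a torsor under the relative Jacobian.

At a point over a curve $C$, the tangent space of $M$ is an extension of $H^0(N_{C/S})$ by $H^1(\cO_C)$. The form $\omega$ identifies $N_{C/S}$ with $\omega_C$, so Serre duality trivializes the determinant of the tangent space. We denote the resulting volume form on $M$ by $\nu$. The form $\Omega$ vanishes on $H^1(\cO_C)$ and induces the Serre pairing up to sign~\cite{Mu1,Be}. Therefore
\begin{equation}\label{eq:nu}
\nu=\pm\,\Omega^n/n!.
\end{equation}

\begin{lemma}\label{lem:regular}
The form $\nu$ is regular on every smooth projective birational model $\overline M$ of $M$.
\end{lemma}

\begin{proof}
A finite \'etale cover of a dense open subset of $M$ carries a family. We push the cycle in (\ref{eq:corr}) forward and take its closure in $\overline M\times S$. This correspondence sends $\omega$ to a regular two-form on $\overline M$ which is a non-zero multiple of $\Omega$. The lemma follows from (\ref{eq:nu}).
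\end{proof}

\begin{lemma}\label{lem:smoothing}
Over $\overline K$, let $E$ be a simple pure one-dimensional twisted sheaf whose Fitting support lies in $|D|$. Then a general deformation of $E$ is a twisted line bundle on a smooth curve.
\end{lemma}

\begin{proof}
Since $\chi(E,E)=-D^2$, the base $W$ of a miniversal deformation is smooth and symplectic of dimension $2n$. We take it to be connected. Suppose that the support map $W\to|D|$ is not dominant. Then a fibre contains a smooth subvariety $W_0$ of dimension greater than $n$, over which the family is supported on a fixed curve $C$.

The cycle in (\ref{eq:corr}) for $W_0$ can then be chosen on $W_0\times C$. After shrinking $W_0$, its components are \'etale over $W_0$, and $\omega$ pulls back to zero on each of them. Thus $W_0$ is isotropic, which is impossible. So the general support is smooth, and a pure sheaf with smooth Fitting support is a line bundle on that support.
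\end{proof}

\subsection{A moduli space with two Lagrangian fibrations}
Let $(T,\beta)$ be a Mukai dual of $(S,\alpha)$. The equivalence $\Phi$ commutes with Serre duality. It therefore determines a non-zero two-form $\omega'$ on $T$ such that the symplectic forms defined by $\omega$ and $\omega'$ correspond. We call $\omega'$ the form \textit{dual} to $\omega$.

\begin{prop}\label{prop:two}
For every $N\geq1$ there is an odd integer $n>N$ with $n\equiv1\pmod N$ and the following property. There are Beauville--Mukai systems $\cM$ on $(S,\alpha)$ and $\cM'$ on $(T,\beta)$, both of genus $n$, such that $\Phi[1]$ induces an isomorphism over $K$ between dense open substacks of $\cM$ and $\cM'$. This isomorphism respects the gerbe structures and sends $\nu$ to $\pm\nu'$.
\end{prop}

\begin{proof}
We first work over $\overline K$. Let $y\in T$. By the Mehta--Ramanathan theorem~\cite[Section~7.2]{HL}, there is a smooth curve $C_y$ in a multiple of $|H|$ on which $P_y$ is a semistable twisted vector bundle. The Brauer group of $C_y$ is zero. By Faltings' criterion for semistability~\cite{Fa}, there is a non-zero $\alpha$-twisted vector bundle $E_y$ on $C_y$ such that
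\begin{equation}\label{eq:orth}
R\Gamma(C_y,E_y\otimes P_y)=0.
\end{equation}

Let $E$ be any non-zero twisted vector bundle on $C_y$ satisfying (\ref{eq:orth}), regarded as a sheaf on $S$. Every $P_z$ is torsion-free, so $E\otimes^LP_z$ is a sheaf on $C_y$. Hence $\Phi(E)$ is locally a complex of vector bundles in degrees $0$ and $1$, and it is exact near $y$. It follows that $\Phi(E)[1]$ is a pure one-dimensional sheaf whose support avoids $y$.

The numerical class of $E_y$ is determined up to a positive rational multiple by two conditions: its support is a multiple of $H$, and $\chi(E_y\otimes P_y)=0$. This ray is Galois invariant and independent of $y$. Fix one point $y_0$, and let $D_0$ and $D'_0$ be the classes of the Fitting supports of $E_{y_0}$ and $\Phi(E_{y_0})[1]$. They are Galois invariant, and
\[
(D_0')^2=-\chi(E_{y_0},E_{y_0})=D_0^2>0.
\]
For every $y$, some positive multiple of $D_0'$ has a member avoiding $y$. Thus $D_0'$ is semiample. Choose a multiple $k$ of $2N$ such that $D=kD_0$ and $D'=kD_0'$ are base point free and defined over $K$, and set $n=k^2D_0^2/2+1$.

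The curve $C_{y_0}$ has genus at least two, so $E_{y_0}^{\oplus k}$ deforms on it to a stable bundle $E$. We may assume that $E$ still satisfies (\ref{eq:orth}). Then $E$ and $\Phi(E)[1]$ are simple pure sheaves with supports in $|D|$ and $|D'|$, and $\Phi$ identifies their deformation spaces. We apply Lemma~\ref{lem:smoothing} to both of them. A general deformation is then a twisted line bundle on a smooth curve on each side.

Let $\cM$ and $\cM'$ be the Beauville--Mukai systems with these numerical classes. They are defined over $K$ and geometrically irreducible. The locus in $\cM$ which $\Phi[1]$ sends into $\cM'$ is open, defined over $K$ and non-empty. The same holds for the inverse functor, which gives the required isomorphism. It commutes with scalar automorphisms because $\Phi$ is linear. The statement about $\nu$ follows from (\ref{eq:nu}).
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic volumes of symmetric powers}
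In this section we prove (\ref{intro:cn}). In the first two subsections, $S$ is any smooth projective geometrically connected surface over a $p$-adic field $F$, with a nowhere vanishing two-form $\omega$.

\subsection{Volumes of surfaces}\label{subsec:vol}
For a finite extension $L/F$, set
\[
a_S(L):=\int_{S(L)}|\omega|.
\]
There is a weak N\'eron model of $S_L$; see~\cite[Sections~3.1 and~3.5]{BLR}. This is a smooth separated $\cO_L$-model $\mathcal{U}$ of finite type such that $\mathcal{U}(\cO_{L_s})=S(L_s)$ for all $s$. Summing over the connected components $U$ of its special fibre, we have
\begin{equation}\label{eq:neron}
a_S(L_s)=\sum_U\#U(k_{L_s})\,q_L^{-s(2+\ord_U\omega)}.
\end{equation}
Let $m_S(L)\in\ZZ\cup\{\infty\}$ be the minimum of $\ord_U\omega$ over the \textit{geometrically connected} components $U$, and let $r_S(L)$ be the number of those which attain it.

We write $s\rightsquigarrow\infty$ to mean that $s\to\infty$ with $s\equiv1$ modulo a fixed sufficiently divisible integer. For such $s$, the components which are not geometrically connected have no $k_{L_s}$-points. The Lang--Weil estimate then gives
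\begin{equation}\label{eq:asymp}
a_S(L_s)=(r_S(L)+o(1))\,q_L^{-s\,m_S(L)}\qquad(s\rightsquigarrow\infty).
\end{equation}
If $m_S(L)=\infty$, this means that $a_S(L_s)=0$.

A \textit{smooth germ} over $L$ is a smooth affine $\cO_L$-scheme with geometrically irreducible special fibre, together with an open immersion of its generic fibre into $S_L$. If $\omega$ has order $m$ along the special fibre, then its $\cO_{L_s}$-points form a subset of $S(L_s)$ of volume $(1+o(1))q_L^{-sm}$. So $m_S(L)$ is also the minimum of the order of $\omega$ over all smooth germs. By base change of germs, we obtain
\begin{equation}\label{eq:mono}
m_S(L')\leq e(L'/L)\,m_S(L)
\end{equation}
for every finite extension $L'/L$.

\subsection{The exponential formula}
Let $S^{(n)}_\circ$ be the variety of reduced subschemes of $S$ of length $n$. The form $\omega^{\boxtimes n}$ descends to it. We define $c_n(S,\omega)$ to be the volume of $S^{(n)}_\circ(F)$. The following relation with mass formulas is standard; compare~\cite{Ya,Pa}.

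\begin{lemma}\label{lem:exp}
We have
\[
\sum_{n\geq0}c_n(S,\omega)x^n=\exp\left(\sum_{L/F}\frac{|d_{L/F}|}{\#\Aut(L/F)}\,a_S(L)\,x^{[L:F]}\right),
\]
where $L$ runs over the isomorphism classes of finite extensions and $d_{L/F}$ is the discriminant.
\end{lemma}

\begin{proof}
Let $A=\prod_iL_i$ be an \'etale $F$-algebra of degree $n$. The closed immersions $\Spec A\to S$ are the $F$-points of an open subset of the Weil restriction $\mathrm{Res}_{A/F}S_A$, and this open subset is \'etale over $S^{(n)}_\circ$. On $F$-points, the image consists of the subschemes isomorphic to $\Spec A$, and each fibre has $\#\Aut(A)$ elements.

On $\mathrm{Res}_{L/F}\mathbb{A}^2$, the product of the conjugates of $dz_1\wedge dz_2$ gives $\cO_L^2$ the volume $|d_{L/F}|$. Also $|N_{L/F}(h)|_F=|h|_L$ for $h\in L$. Hence $A$ contributes
\[
\frac{1}{\#\Aut(A)}\prod_i|d_{L_i/F}|\,a_S(L_i)
\]
to $c_n(S,\omega)$. Summing over $A$ gives the formula.
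\end{proof}

\subsection{Integration of the gerbe}
We return to a twisted K3 surface $(S,\alpha)$ over $F$. We say that $\alpha$ is \textit{pointwise trivial} if it vanishes at every closed point of $S$. This condition is preserved by finite extensions of $F$. For a Beauville--Mukai system $\cM\to M$, let
\[
\mathrm{ob}\colon M(F)\to\Br(F)=\QQ/\ZZ
\]
be the function given by the class of the gerbe.

We use the following results of Lichtenbaum~\cite{Li} on a smooth projective geometrically connected curve $C$ over $F$ with Jacobian $J$.
\begin{enumerate}
\item[(L1)] A class in $\Br(C)$ which vanishes at all closed points is zero.
\item[(L2)] The obstruction homomorphism $\Pic_{C/F}(F)\to\Br(F)$ vanishes on $J(F)$ if and only if $\Pic^1_{C/F}(F)\neq\emptyset$, that is, if and only if $C$ has period one.
\item[(L3)] If $C$ has odd genus and period one, then it has a divisor of degree one. In that case the obstruction homomorphism is zero.
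\end{enumerate}

\begin{prop}\label{prop:chi}
Suppose that $\alpha$ is pointwise trivial. For every Beauville--Mukai system of odd genus $n$, we have
\[
\int_{M(F)}e^{2\pi i\,\mathrm{ob}}\,|\nu|=c_n(S,\omega),
\]
and the integral converges absolutely.
\end{prop}

\begin{proof}
Absolute convergence follows from Lemma~\ref{lem:regular}.

Let $M_n\to|D|^{\mathrm{sm}}$ be the untwisted relative Picard scheme of degree $n$. If $Z=x_1+\cdots+x_n$ is a general divisor on a smooth member $C$, then $H^0(\omega_C(-Z))=0$. So $Z$ does not move on $C$, and $C$ is the only member of $|D|$ which contains $Z$. This gives a birational map $S^{(n)}_\circ\dashrightarrow M_n$.

Its differential sends the subspace $\bigoplus_jT_{x_j}C$ to $H^1(\cO_C)$, by the transpose of the evaluation isomorphism
\[
H^0(\omega_C)\to\bigoplus_j\omega_C|_{x_j}.
\]
The induced map $\bigoplus_jN_{C/S}|_{x_j}\to H^0(N_{C/S})$ on the quotients is the inverse of the same isomorphism. The two determinants cancel, so $\nu$ pulls back to $\pm\omega^{\boxtimes n}$. Therefore $c_n(S,\omega)$ is the volume of $M_n(F)$.

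By Fubini's theorem, it remains to prove that for each $C\in|D|^{\mathrm{sm}}(F)$ we have
\begin{equation}\label{eq:fibre}
\int_{M_C(F)}e^{2\pi i\,\mathrm{ob}}=\vol\big(\Pic^n_{C/F}(F)\big),
\end{equation}
where both measures are induced by the same Haar measure on $J(F)$. By (L1) we have $\alpha|_C=0$, so the gerbe $\cM_C$ is isomorphic to a component of the Picard stack of $C$. If $C$ has period one, then both sides of (\ref{eq:fibre}) equal $\vol J(F)$ by (L3).

Suppose that the period is greater than one. By (L2), the left hand side is either an integral over the empty set or a constant times the integral of a non-trivial character of $J(F)$. So it is zero. The period divides $2n-2$, which is coprime to the odd number $n$. Hence $\Pic^n_{C/F}(F)$ is empty, and the right hand side is zero as well.
\end{proof}

\begin{thm}\label{thm:sym}
Let $(T,\beta)$ be a Mukai dual of $(S,\alpha)$ over a field $K$ of characteristic zero, with dual forms $\omega$ and $\omega'$. For every $N\geq1$ there is $n>N$ with $n\equiv1\pmod N$ such that
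\[
c_n(S_F,\omega)=c_n(T_F,\omega')
\]
for every embedding of $K$ into a $p$-adic field $F$ over which $\alpha$ and $\beta$ are pointwise trivial.
\end{thm}

\begin{proof}
Take $n$, $\cM$ and $\cM'$ as in Proposition~\ref{prop:two}. Outside sets of measure zero, $M(F)$ and $M'(F)$ are identified, together with their measures and their functions $\mathrm{ob}$. Now apply Proposition~\ref{prop:chi} to both.
\end{proof}

\section{Cancellation of symmetric powers}\label{sec:cancel}
In this section we show that finitely many suitable symmetric powers determine the volume of a surface. The surfaces are as in Subsection~\ref{subsec:vol}, over a $p$-adic field $F^0$.

\subsection{The statement}

\begin{defn}\label{def:bounded}
Let $d\geq1$. We say that $(S,\omega)$ is \textit{$d$-bounded} if there are $\lambda_S\in\QQ$ and an extension $F'/F^0$ of degree at most $d$ such that
\[
m_S(L)\geq e(L/F^0)\,\lambda_S
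\]
for every finite extension $L/F^0$, with equality whenever $L$ contains $F'$.
\end{defn}

This condition does not depend on the scaling of $\omega$. We will deduce it from semistable reduction in Proposition~\ref{prop:bounded}.

\begin{thm}\label{thm:cancel}
Let $d=n_0<n_1<\cdots<n_d<p$ be integers with $n_i\equiv1\pmod{n_{i-1}!}$ for $1\leq i\leq d$. Let $(S,\omega)$ and $(T,\omega')$ be $d$-bounded. Suppose that
\[
c_{n_i}(S_L,\omega)=c_{n_i}(T_L,\omega')
\]
for $1\leq i\leq d$ and for every finite tame extension $L/F^0$. Then $a_S(F^0)=a_T(F^0)$.
\end{thm}

\subsection{The size of the difference}
In the rest of this section, all fields are finite tame extensions of $F^0$. An extension of degree less than $p$ of such a field is again of this type. Set
\[
\delta:=a_S-a_T,\quad m(L):=\min\{m_S(L),m_T(L)\},\quad \lambda(L):=e(L/F^0)\min\{\lambda_S,\lambda_T\}.
\]

By (\ref{eq:neron}), the trace formula and Deligne's theory of weights, $\delta(L_s)$ is a finite linear combination of sequences $\gamma^s$ with $|\gamma|\in q_L^{\frac12\ZZ}$. For $s\rightsquigarrow\infty$, we collect the terms whose bases differ by a root of unity and write
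\[
\delta(L_s)=\sum_jb_j\gamma_j^{s},
\]
where $b_j\neq0$ and no ratio $\gamma_i/\gamma_j$ with $i\neq j$ is a root of unity. This identity also holds for $s=1$. Define $\mu(L)\in\frac12\ZZ\cup\{\infty\}$ by $\max_j|\gamma_j|=q_L^{-\mu(L)}$, with $\mu(L)=\infty$ if the sum is empty. Thus $\mu(L)=\infty$ implies $\delta(L)=0$. If $\mu(L)<\infty$, then
\begin{equation}\label{eq:limsup}
0<\limsup_{s\rightsquigarrow\infty}\,q_L^{s\mu(L)}|\delta(L_s)|<\infty.
\end{equation}
Indeed, along any sufficiently divisible progression, the mean square of this sequence is the sum of $|b_j|^2$ over the dominant $\gamma_j$. By (\ref{eq:asymp}) and $d$-boundedness, we have
\begin{equation}\label{eq:ineq}
\mu(L)\geq m(L)\geq\lambda(L).
\end{equation}
We use the normalized quantities
\[
\widetilde\mu(L):=\mu(L)-\lambda(L)\geq0,\qquad\theta(L):=1+\lambda(L)-m(L)\leq1.
\]

We need two lemmas. The first shows that the same finite set of extensions appears in Lemma~\ref{lem:exp} as $s$ varies.

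\begin{lemma}\label{lem:tame}
Let $n<p$. For $s\rightsquigarrow\infty$, the functor $L\mapsto L\otimes_FF_s=L_s$ is an equivalence from the groupoid of extensions of $F$ of degree at most $n$ to the corresponding groupoid for $F_s$. It preserves ramification indices and residue degrees.
\end{lemma}

\begin{proof}
Put $q=q_F$. An \'etale algebra of degree at most $n$ is tame. It corresponds to a finite set with two permutations $\tau$ and $\phi$ such that $\phi\tau\phi^{-1}=\tau^q$, and base change to $F_s$ replaces $\phi$ by $\phi^s$. Since $q$ is coprime to $n!$, we may assume that $s\equiv1$ and $q^s\equiv q$ modulo $n!$. Then neither the pair $(\tau,\phi)$ nor the relation changes.
\end{proof}

The second lemma selects the symmetric power which we use over a given field.

\begin{lemma}\label{lem:gap}
For every $F$ there are $n\in\{n_1,\ldots,n_d\}$ and $\sigma\geq1/d$ such that
\[
\theta(L)\leq e(L/F)\,\sigma\quad\text{whenever }[L:F]\leq n,
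\]
with equality for some $L$ whose degree over $F$ divides $n-1$.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the maximum of $\theta(L)/e(L/F)$ over the extensions with $[L:F]\leq n_i$. Take $F'$ as in Definition~\ref{def:bounded} for the surface with the smaller value of $\lambda_S,\lambda_T$. A compositum $FF'$ has degree at most $d$ over $F$ and satisfies $\theta(FF')=1$. Hence
\[
1/d\leq\sigma_0\leq\sigma_1\leq\cdots\leq\sigma_d.
\]
Suppose that $\theta(L)/e\geq1/d$, where $e=e(L/F)$. Then $e\leq d$, and $\theta(L)$ is the unique element of $(0,1]$ which is congruent to $e\lambda(F)$ modulo $\ZZ$. So the $d+1$ numbers $\sigma_i$ take at most $d$ values, and $\sigma_{i-1}=\sigma_i$ for some $i$. Take $n=n_i$ and $\sigma=\sigma_i$. The maximum is attained in a degree at most $n_{i-1}$, and this degree divides $n_i-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cancel}}
Suppose that $\delta(F^0)\neq0$. Then the infimum $\mu_0$ of $\widetilde\mu$ over all tame extensions is finite, and it is non-negative by (\ref{eq:ineq}). Call a field $F$ \textit{extremal} if $\widetilde\mu(F)<\mu_0+1/(2d)$. Fix an extremal field $F$, put $q=q_F$, and take $n$ and $\sigma$ from Lemma~\ref{lem:gap}. Below, $L$ runs over the finitely many extensions of $F$ of degree at most $n$. We write $e$ and $f$ for the ramification index and the residue degree of $L/F$.

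\medskip
\noindent\textit{Step 1: a linear relation.}
We apply Lemma~\ref{lem:exp} over $F_s$, with $x$ replaced by $q^{s(1+\lambda(F)-\sigma)}x$. We have $|d_{L_s/F_s}|=q^{-sf(e-1)}$. By Lemma~\ref{lem:tame}, the argument of the exponential becomes, modulo $x^{n+1}$,
\[
A_S(x)=\sum_Lw_L\,a_S(L_s)\,x^{ef},\qquad w_L:=\frac{q^{sf(1+\lambda(L)-e\sigma)}}{\#\Aut(L/F)}.
\]
Define $A_T$ in the same way. By hypothesis, $\exp(A_S)$ and $\exp(A_T)$ have the same coefficient of $x^n$.

By (\ref{eq:asymp}), the number $w_L(a_S(L_s)+a_T(L_s))$ is asymptotic to a positive multiple of $q^{sf(\theta(L)-e\sigma)}$, or is zero if $m(L)=\infty$. So the coefficients of $A_S$ and $A_T$ are non-negative and bounded as $s\rightsquigarrow\infty$. Moreover, in some degree dividing $n-1$, the coefficient of $A_S+A_T$ is bounded away from zero. Write
\[
\int_0^1\exp\big(tA_S+(1-t)A_T\big)\,dt=\sum_{j\geq0}h_j(s)\,x^j.
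\]
It follows that
\begin{equation}\label{eq:h}
0\leq h_j(s)=O(1),\qquad\liminf_{s\rightsquigarrow\infty}h_{n-1}(s)>0.
\end{equation}
The product of this integral with $A_S-A_T$ is $\exp(A_S)-\exp(A_T)$. Taking the coefficient of $x^n$, we obtain
\begin{equation}\label{eq:relation}
\sum_Lh_{n-ef}(s)\,w_L\,\delta(L_s)=0.
\end{equation}

\medskip
\noindent\textit{Step 2: the ramified terms are negligible.}
Set $\kappa(L):=\widetilde\mu(L)-1+e\sigma$. Then $w_L\delta(L_s)=O(q^{-sf\kappa(L)})$. By (\ref{eq:ineq}) and Lemma~\ref{lem:gap},
\begin{equation}\label{eq:kappa}
\kappa(L)=\big(\mu(L)-m(L)\big)+\big(e\sigma-\theta(L)\big)\geq0
\end{equation}
whenever $\mu(L)$ is finite. The terms with $\mu(L)=\infty$ vanish.

If $e\geq2$, the extremality of $F$ gives
\[
\kappa(L)>\kappa(F)+\sigma-\frac1{2d}>\kappa(F).
\]
If $e=1$, then $\kappa(L)-\kappa(F)=\mu(L)-\mu(F)$. This difference lies in $\frac12\ZZ\cup\{\infty\}$ and is greater than $-\frac12$, so $\kappa(L)\geq\kappa(F)$.

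Suppose that $\kappa(F)>0$. Then $f\kappa(L)>\kappa(F)$ for every $L\neq F$. We multiply (\ref{eq:relation}) by $q^{s\kappa(F)}$. All terms with $L\neq F$ tend to zero, whereas the term with $L=F$ does not, by (\ref{eq:limsup}) and (\ref{eq:h}). This is a contradiction. Hence $\kappa(F)=0$, and (\ref{eq:kappa}) gives
\[
\mu(F)=m(F),\qquad\theta(F)=\sigma.
\]
In particular, all the ramified terms of (\ref{eq:relation}) tend to zero.

\medskip
\noindent\textit{Step 3: the unramified terms.}
Put $m=m(F)$. For $f\leq n$ we have $\theta(F_f)\leq\sigma=\theta(F)$, so $m(F_f)\geq m$. By (\ref{eq:mono}), we get $m(F_f)=m$.

Fix weak N\'eron models of $S_F$ and $T_F$. In each of them, consider the geometric components of the special fibre along which the two-form has order exactly $m$. For $f\geq1$, let $\epsilon(f)$ be the number of such components for $S$ which are defined over $k_{F_f}$, minus the corresponding number for $T$. There is an integer $N$ such that $\epsilon(f)$ depends only on $\gcd(f,N)$.

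By (\ref{eq:asymp}), for $f\leq n$ we have
\[
w_{F_f}\,\delta(F_{fs})=\frac{q^{sfm}}{f}\,\delta(F_{fs})\longrightarrow\frac{\epsilon(f)}f\qquad(s\rightsquigarrow\infty).
\]
Since $\mu(F)=m$, we have $\epsilon(1)\neq0$. Now (\ref{eq:h}) and (\ref{eq:relation}) show that $\epsilon(1)\epsilon(f)<0$ for some $f\leq n$. For this $f$ we have $\mu(F_f)=m(F_f)=m$, so $F_f$ is again extremal.

We may therefore repeat the whole argument over $F_f$, using the base changes of the same models. The corresponding function is $f'\mapsto\epsilon(ff')$. Continuing in this way, we obtain an infinite sequence
\[
1=f_0\mid f_1\mid f_2\mid\cdots
\]
along which $\epsilon(f_i)$ alternates in sign. But $\gcd(f_i,N)$ is eventually constant. This contradiction proves the theorem.\qed

\section{Duality for K3 fibrations}
In this section we prove Theorem~\ref{thm:main}. By Lemma~\ref{lem:untwisted}, we may assume that we are in case (b). We fix dual forms $\omega$ and $\omega'$ on the generic fibres $S$ and $T$.

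\subsection{Spreading out}\label{subsec:spread}
We use weak semistable reduction~\cite[Theorem~0.3]{AK} for a projective compactification of $f$. It provides an alteration $B_1$ of the base, with $B_1$ smooth, and a modification $X_1$ of the main component of the pullback. The morphism $f_1\colon X_1\to B_1$ is proper, flat and toroidal, it has reduced fibres, and the boundary of $X_1$ is the preimage of the boundary of $B_1$. Consider the line bundle
\[
\mathcal{L}:=\det\Omega^1_{X_1/B_1}(\log).
\]
It has the following two properties.
\begin{enumerate}
\item[(i)] \'Etale locally, $\mathcal{L}$ is generated by $d\log z_1\wedge d\log z_2$, where $z_1$ and $z_2$ are invertible away from the boundary.
\item[(ii)] On the smooth locus of $f_1$ we have $\mathcal{L}=\Omega^2_{X_1/B_1}$.
\end{enumerate}
The second property holds because the pullback of the reduced boundary of $B_1$ is reduced. We make the same construction for $g$. We also fix log resolutions $\widetilde X\to X$ and $\widetilde Y\to Y$ which are isomorphisms on the generic fibres.

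Choose a finitely generated subring $R\subset\CC$, smooth over $\ZZ$, over which all of these objects and the Brauer classes are defined and keep the above properties. We use the same letters for the models over $R$. Let $k_0$ be the fraction field of $R$. We may assume that $P$, $\omega$ and $\omega'$ are defined over $K=k_0(B)$. We will enlarge $R$ finitely many times.

Let $R\to k$ be a homomorphism to a finite field with $q$ elements. Let $\cO=W(k)$, with fraction field $F$. The lifts $R\to\cO$ form a $p$-adic polydisc, and the non-injective lifts lie in a countable union of sets of measure zero. We choose an injective lift.

A point $b\in B(\cO)$ is called \textit{generic} if it sends $\Spec F$ to the generic point of $B_{k_0}$. Since $k_0$ is countable, almost every point is generic. A generic point defines an embedding $K\to F$, and we write $S_b$ and $T_b$ for the resulting surfaces over $F$.

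\begin{prop}\label{prop:bounded}
There is an integer $d$, independent of $k$ and $b$ and valid after any enlargement of $R$, such that $(S_b,\omega)$ and $(T_b,\omega')$ are $d$-bounded for all generic $b$.
\end{prop}

\begin{proof}
It suffices to treat $S_b$. Let $d_1$ be the degree of the alteration. Let $d_2$ bound the number of irreducible components of the geometric fibres of $f_1$ over $R$. The point $b$ lifts to $B_1$ over an extension $F'/F$ of degree at most $d_1$, and by properness it lifts to $B_1(\cO_{F'})$.

Let $\mathcal{S}$ be the pullback of $X_1$ to $\cO_{F'}$. It is proper and flat with geometrically reduced special fibre. Its generic fibre is smooth and maps birationally onto $(S_b)_{F'}$. In particular, $\mathcal{S}$ is normal and is smooth at the generic points of its special fibre.

Let $m$ be the least order of $\omega$ along a component of the special fibre. After an unramified extension of $F'$ of degree at most $d_2$, some component of order $m$ is geometrically irreducible. It gives a smooth germ, so $m_{S_b}(L)\leq e(L/F')m$ for every finite extension $L/F'$.

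For the opposite inequality, let $\pi$ be a uniformizer of $F'$. By (ii) and normality, $\pi^{-m}\omega$ is a regular section of $\mathcal{L}$ on $\mathcal{S}$. Take a smooth germ over $L$, and let $V$ be the strict henselization of its local ring at the generic point of the special fibre. By properness there is a morphism $\Spec V\to\mathcal{S}$. By (i), we have
\[
\pi^{-m}\omega=h\,d\log z_1\wedge d\log z_2,\qquad h\in V,\quad z_1,z_2\in\operatorname{Frac}(V)^\times.
\]
A uniformizer of $L$ is a uniformizer of $V$. So each $z_j$ is a constant times a unit of $V$, and $d\log z_j$ is regular. Hence $\omega$ has order at least $e(L/F')m$ on the germ.

We have shown that $m_{S_b}(L)=e(L/F')m$ whenever $L\supset F'$. For arbitrary $L/F$, we apply (\ref{eq:mono}) to a compositum $LF'$. This proves that $S_b$ is $d_1d_2$-bounded, with $\lambda_{S_b}=m/e(F'/F)$.
\end{proof}

\begin{prop}\label{prop:fibres}
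After enlarging $R$, we have $a_{S_b}(F)=a_{T_b}(F)$ for all $k$ and all generic $b\in B(\cO)$.
\end{prop}

\begin{proof}
Take $d$ from Proposition~\ref{prop:bounded} and set $n_0=d$. For $1\leq i\leq d$, let $n_i$ be the integer given by Theorem~\ref{thm:sym} over $K$ for $N=n_{i-1}!$. Invert $n_d!$ in $R$, so that $p>n_d$.

A closed point of $S_b$ with residue field $L$ extends to an $\cO_L$-point of $X$, because $f$ is proper. Since $\Br(\cO_L)=0$, the class $\alpha$ is pointwise trivial on $S_b$. The same holds for $\beta$ on $T_b$. So Theorem~\ref{thm:sym} applies over every finite extension of $F$, and we conclude by Theorem~\ref{thm:cancel}.
\end{proof}

\subsection{Comparison of point counts}
Write $K_{\widetilde X/X}=\sum_ja_jE_j$, where the $a_j$ are non-negative integers. Let $E_J^\circ$ be the locally closed strata of the exceptional divisor, including its complement for $J=\emptyset$. For a locally closed subscheme $Z\subset B_k$, set
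\[
N_X(Z):=\sum_J\#(E_J^\circ\times_BZ)(k)\prod_{j\in J}\frac{q-1}{q^{a_j+1}-1}.
\]
Define $N_Y(Z)$ in the same way. When $X$ is smooth we take $\widetilde X=X$, so that $N_X(Z)=\#f^{-1}(Z)(k)$.

\begin{prop}\label{prop:count}
After enlarging $R$, we have $N_X(Z)=N_Y(Z)$ for all $k$ and $Z$.
\end{prop}

\begin{proof}
The statement is local on $B$. We may therefore assume that $\omega_X^{\otimes r}$ and $\omega_Y^{\otimes r}$ have generators $\xi_X$ and $\xi_Y$ over $R$, for some $r\geq1$. They define measures $\rho_X=|\xi_X|^{1/r}$ on $\widetilde X(\cO)$ and $\rho_Y=|\xi_Y|^{1/r}$ on $\widetilde Y(\cO)$. By the standard computation on a log resolution~\cite[Proposition~3.4]{Ito}, the set of points whose reduction lies over $Z$ has $\rho_X$-measure $q^{-\dim X}N_X(Z)$. The same holds for $Y$, and $\dim X=\dim Y$. So it is enough to prove that $f_*\rho_X=g_*\rho_Y$.

Choose a non-zero rational top degree form $\eta$ on $B$. Then
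\[
\xi_X=u\,(\omega\wedge\eta)^{\otimes r},\qquad\xi_Y=u'\,(\omega'\wedge\eta)^{\otimes r}
\]
for some $u,u'\in K^\times$. By Fubini's theorem, $f_*\rho_X=|u(b)|^{1/r}a_{S_b}(F)\,|\eta|$, and similarly for $g$. Proposition~\ref{prop:fibres} gives
\begin{equation}\label{eq:measures}
f_*\rho_X=|u/u'|^{1/r}\,g_*\rho_Y.
\end{equation}

We claim that $u/u'$ is a unit on $B_\CC$. Suppose that it vanishes along a prime divisor $\Delta$. After shrinking $B$ and enlarging $R$, we may assume that $\Delta$ is Cartier and that $u/u'$ is regular and vanishes on $\Delta$. Then (\ref{eq:measures}) implies
\[
N_X(\Delta)\leq q^{-1/r}N_Y(\Delta).
\]
The discrepancies are non-negative, so $N_Y(\Delta)=O(q^{\dim X-1})$. On the other hand, $f^{-1}(\Delta)$ contains a prime divisor of $X$, which we may assume to have geometrically irreducible fibres over $R$. It meets the open stratum, so $N_X(\Delta)\geq(1+o(1))q^{\dim X-1}$. This is a contradiction for large $q$. Poles are excluded in the same way, and the claim follows because $B$ is normal.

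After enlarging $R$, the function $u/u'$ is a unit over $R$. Its absolute value on $B(\cO)$ is then one, and (\ref{eq:measures}) proves the proposition.
\end{proof}

\subsection{Hodge numbers and direct images}
We use the following theorem of Katz~\cite{Ka}. If two separated schemes of finite type over $R$ have the same number of points over every finite field over $R$, then their base changes to $\CC$ have the same Hodge--Deligne polynomial $E(-;u,v)$.

\begin{thm}\label{thm:final}
Under the assumptions of Theorem~\ref{thm:main}, we have $E_{\mathrm{st}}(X)=E_{\mathrm{st}}(Y)$. If $X$ and $Y$ are smooth, then $E(f^{-1}Z)=E(g^{-1}Z)$ for every subvariety $Z\subset B$, and
\[
Rf_*\QQ_X\cong Rg_*\QQ_Y,\qquad
\mathcal{K}^{\mathrm{top}}_B(D^b(X,\alpha))_{\QQ}\cong\mathcal{K}^{\mathrm{top}}_B(D^b(Y,\beta))_{\QQ}.
\]
\end{thm}

\begin{proof}
The stringy $E$-function~\cite{Ba2} is
\[
E_{\mathrm{st}}(X)=\sum_JE(E_J^\circ)\prod_{j\in J}E(\mathbb{P}^{a_j})^{-1}.
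\]
We multiply the identity $N_X(B)=N_Y(B)$ by the product of the numbers $\#\mathbb{P}^{a}(k)$, where $a$ runs over the discrepancies of both resolutions. It becomes an equality between the point counts of two schemes of finite type over $R$. By Katz's theorem, $E_{\mathrm{st}}(X)=E_{\mathrm{st}}(Y)$.

Now let $X$ and $Y$ be smooth. After spreading out $Z$, the same argument gives $E(f^{-1}Z)=E(g^{-1}Z)$. Proposition~\ref{prop:count} applied to points shows that, on $B_k$, the complexes $Rf_*\overline\QQ_\ell$ and $Rg_*\overline\QQ_\ell$ have the same Frobenius traces over all finite extensions of $k$. By the Chebotarev density theorem, they have the same class in the Grothendieck group.

Both complexes are pure of weight zero, so their $i$-th perverse cohomology sheaves are pure of weight $i$. These sheaves therefore have the same semisimplification for each $i$. By the decomposition theorem and geometric semisimplicity~\cite[Section~5]{BBD}, the two complexes are isomorphic over $\overline k$. For sufficiently large $R$, the comparison in~\cite[Section~6]{BBD} gives an isomorphism over $\CC$ with $\overline\QQ_\ell$-coefficients.

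The space $\operatorname{Hom}(Rf_*\QQ_X,Rg_*\QQ_Y)$ is finite dimensional and commutes with extension of coefficients. The isomorphisms form a Zariski open subset of it, which we have shown to be non-empty. This subset has a rational point, so $Rf_*\QQ_X\cong Rg_*\QQ_Y$.

Finally, relative topological K-theory commutes with proper pushforward, and a torsion twist has no effect after rationalization. This gives
\[
\mathcal{K}^{\mathrm{top}}_B(D^b(X,\alpha))_{\QQ}\cong\bigoplus_{i\in\ZZ}Rf_*\QQ_X[2i];
\]
see~\cite{Mo,GS} and~\cite[Section~3]{PT}. The same formula holds for $Y$, and the last isomorphism follows.
\end{proof}

\begin{thebibliography}{MMY}

\bibitem[Ab]{Ab} R.~Abuaf, \emph{Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers}, arXiv:2609.08917.

\bibitem[AK]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

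\bibitem[An]{An} P.~Angelinos, \emph{$p$-adic integration for derived equivalent abstract Hitchin systems}, Ph.D. thesis, 2023.

\bibitem[Ba1]{Ba1} V.~Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, New trends in algebraic geometry, Cambridge Univ. Press, 1999.

\bibitem[Ba2]{Ba2} V.~Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, arXiv:alg-geom/9711008.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Be]{Be} A.~Beauville, \emph{Syst\`emes hamiltoniens compl\`etement int\'egrables associ\'es aux surfaces K3}, Sympos. Math. XXXII, Academic Press, 1991.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BM]{BM} T.~Bridgeland and A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. \textbf{11} (2002).

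\bibitem[COW]{COW} F.~Carocci, G.~Orecchia and D.~Wyss, \emph{BPS invariants from $p$-adic integrals}, arXiv:2112.12103.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[GS]{GS} M.~Groechenig and S.~Shen, \emph{Complex K-theory of moduli spaces of Higgs bundles}, arXiv:2212.10695.

\bibitem[GWZ1]{GWZ} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020).

\bibitem[GWZ2]{GWZ2} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{$\chi$-independence for K3-surfaces via $p$-adic integration}, preprint.

\bibitem[HaTh]{HaTh} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. \textbf{153} (2003).

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

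\bibitem[HT]{HT} B.~Hassett and Y.~Tschinkel, \emph{Rational points on K3 surfaces and derived equivalence}, arXiv:1411.6259.

\bibitem[Ito]{Ito} T.~Ito, \emph{Stringy Hodge numbers and $p$-adic Hodge theory}, arXiv:math/0211378.

\bibitem[Ka]{Ka} N.~Katz, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008).

\bibitem[Li]{Li} S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969).

\bibitem[LW]{LW} F.~Loeser and D.~Wyss, \emph{Motivic integration on the Hitchin fibration}, Algebr. Geom. \textbf{8} (2021).

\bibitem[MMY]{MMY} C.~Meachan, G.~Mongardi and K.~Yoshioka, \emph{Derived equivalent Hilbert schemes of points on K3 surfaces which are not birational}, arXiv:1802.00281.

\bibitem[Mo]{Mo} T.~Moulinos, \emph{Derived Azumaya algebras and twisted K-theory}, Adv. Math. \textbf{351} (2019).

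\bibitem[Mu1]{Mu1} S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984).

\bibitem[Mu2]{Mu2} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces. I}, Vector bundles on algebraic varieties, Tata Inst. Fund. Res., 1987.

\bibitem[Pa]{Pa} L.~Pagano, \emph{Motivic zeta function of the Hilbert schemes of points on a surface}, arXiv:2012.07026.

\bibitem[PS]{PS} M.~Popa and C.~Schnell, \emph{Derived invariance of the number of holomorphic 1-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[PT]{PT} T.~P\u{a}durariu and Y.~Toda, \emph{Topological K-theory of quasi-BPS categories for Higgs bundles}, arXiv preprint, 2024.

\bibitem[Sa]{Sa} J.~Sawon, \emph{Lagrangian fibrations on Hilbert schemes of points on K3 surfaces}, arXiv:math/0509224.

\bibitem[Ya]{Ya} T.~Yasuda, \emph{The wild McKay correspondence and $p$-adic measures}, arXiv:1412.5260.

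\bibitem[Yo]{Yo} K.~Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. \textbf{45} (2006).

\end{thebibliography}

\end{document}
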